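\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{pro}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newcommand{\R}{\mathbf R}
\newcommand{\cH}{\mathcal H}
\newcommand{\ep}{\epsilon}
\newcommand{\bt}{\mathbf t}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{\bf Asterisk-shaped Singularities and Partial Regularity\\ in the Unstable Obstacle Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine all degenerate singularities of the equation
$$\Delta u=-\chi_{\{u>0\}}$$
in the plane. Each of them is isolated, and near it $\{u>0\}$ is an \emph{asterisk} of $k\ge4$ cusps meeting at equal angles. The solution vanishes like $r^{k/2}$ if $k\ge5$ and like $r^2/|\log r|$ if $k=4$. Every $k\ge 4$ occurs. In $\R^n$ we show that the singular set of any non-trivial solution has Hausdorff dimension at most $n-2$. This settles the questions of J.~Andersson and G.S.~Weiss on the shape of planar degenerate singularities and on the size of the degenerate set.
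\end{abstract}

\noindent{\small{\bf AMS Classification:} 35R35, 35J61, 35B40.}\\
{\small{\bf Keywords:} free boundary, unstable problem, degenerate point, cusp, frequency formula, partial regularity.}

\section{Introduction}
This paper is about the degenerate points of the unstable obstacle problem
\begin{equation}\label{eq}
\Delta u=-\chi_{\{u>0\}}\quad\text{in }\Omega\subset\R^n,
\end{equation}
that is, the points at which $u$ vanishes faster than quadratically. The equation comes from solid combustion (see \cite{MW}). In the plane it also describes steady vortex patches, and related equations govern rotating patches \cite{WZZ} and problems of optimal control \cite{FMP}.

R.~Monneau and G.S.~Weiss \cite{MW} proved that the singular set $\{u=0\}\cap\{\nabla u=0\}$ has dimension at most $n-2$ for solutions without degenerate points. J.~Andersson and G.S.~Weiss \cite{AW} then constructed a planar solution with a cross-shaped singularity and another with a degenerate point. They could not decide whether the latter is an asterisk or an accumulation of small components of $\{u>0\}$ (``pulses''). They asked whether the degenerate set can be large, what isolated degenerate singularities look like, and whether a solution can vanish to infinite order. Points where the second derivatives are unbounded have since been analysed by Andersson, Shahgholian and Weiss \cite{ASW1,ASW2,ASW3}. For degenerate points the closest result known to us is due to N.~Soave and S.~Terracini \cite{ST}, who excluded vanishing of infinite order. They also proved partial regularity for a two-phase equation that has no degenerate points, and recorded the case of \eqref{eq} as open.

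We answer the two remaining questions. In every dimension the whole singular set of a non-trivial solution has dimension at most $n-2$ (Theorem \ref{dim}). In the plane, at every degenerate point there is an integer $k\ge4$ such that, in suitably rotated polar coordinates,
$$
u=-A\,r^{k/2}\Big(\big|\sin\tfrac{k\phi}2\big|+o(1)\Big),\qquad
A=\begin{cases}\text{a positive constant},&k\ge5,\\ \pi/(16|\log r|),&k=4.\end{cases}
$$
Near the point, $\{u>0\}$ consists of exactly $k$ cusps, of width asymptotic to $kAr^{k/2-1}$ (Theorem \ref{shape}). In particular pulses never accumulate. No symmetry or stability is assumed. Finally every $k\ge4$ is realised, and the example of \cite{AW} is an asterisk with four cusps (Corollary \ref{exist}).

The proof begins with a frequency formula and concentration compactness, following the treatment of degenerate stagnation points of water waves by E.~Varvaruca and G.S.~Weiss \cite{VW} (see also \cite{KW}). This gives the dimension bound and the blow-up limits. It cannot give the shape, because a thin strip and a row of pulses have the same limit. We tell them apart by the energy of the derivative of $u$ along the strip, taken in the natural coordinate of a corrected Hopf differential. Two divergence identities, one of them cubic in $\nabla u$, show that to leading order this energy can only increase towards the degenerate point, where it has to vanish. Used at the next order, the same identities exclude even a single defect of the strip.

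\section{Notation}
The set $\Omega\subset\R^n$, $n\ge2$, is open and connected. Solutions belong to $W^{2,p}_{loc}$ for all $p<\infty$. We write $u^\pm=\max(\pm u,0)$, $\Sigma(u)=\{u=0\}\cap\{\nabla u=0\}$ and
$$S(x^0,r)=\Big(r^{1-n}\int_{\partial B_r(x^0)}u^2\Big)^{1/2}.$$
The centre is omitted when it is the origin or is clear from the context. $\cH^s$ is Hausdorff measure and $\cH^s_\infty$ is Hausdorff content. In the plane $z=x+iy=re^{i\phi}$ and $v_z=(v_x-iv_y)/2$, and conformal means injective and holomorphic. Constants $C$ do not depend on the index of a sequence, and subsequences are not relabelled.

\section{Preliminaries}
We collect here the results that will be quoted.

\begin{defi}[Degeneracy]
A point $x^0\in\Sigma(u)$ is \emph{degenerate} if $\liminf_{r\to0}r^{-2}S(x^0,r)=0$. The set of these points is $\Sigma_d(u)$.
\end{defi}

\begin{pro}[Monotonicity and blow-up; \cite{W}, {\cite[Proposition 5.1]{MW}}]\label{mw}
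Let $u$ solve \eqref{eq} and let $x^0\in\Sigma(u)$. Then
$$\Phi_{x^0}(r)=r^{-n-2}\int_{B_r(x^0)}(|\nabla u|^2-2u^+)-2r^{-4}S(x^0,r)^2$$
is non-decreasing, and $\Phi_{x^0}(0+)\le0$. The point is degenerate if and only if $\Phi_{x^0}(0+)=0$, and then $r^{-2}S(x^0,r)\to0$. Otherwise every sequence $r_j\to0$ has a subsequence along which positive multiples of $u(x^0+r_j\cdot)$ converge in $C^1_{loc}(B_1)$ to a non-zero function, homogeneous of degree $2$, which is harmonic or solves \eqref{eq}.
\end{pro}

\begin{rem}\label{three}
In one variable \eqref{eq} has no non-zero solution homogeneous of degree $2$. In the plane there is exactly one up to rotation. It is positive in three sectors of opening $\pi/6$ and negative in three sectors of opening $\pi/2$. See \cite[Remark 3.3]{ASW2}, which corrects \cite{MW,AW} on this point.
\end{rem}

\begin{pro}[Symmetric solutions; {\cite[Proposition 4.1]{AW}}, after reflection]\label{aw}
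For each integer $k\ge2$ and $M>0$ there are $\kappa\in\R$ and a solution $u\in C(\overline{B_1})$ of \eqref{eq} in $B_1\subset\R^2$, invariant under rotation by $2\pi/k$, with $u(0)=0$ and $u=M\cos k\phi-\kappa$ on $\partial B_1$.
\end{pro}

\begin{theo}[Concentration compactness; \cite{D,EM}]\label{em}
If superharmonic functions $v_j$ converge to $v$ weakly in $W^{1,2}_{loc}(\R^2)$, then $(\partial_zv_j)^2\to(\partial_zv)^2$ in the sense of distributions. The statement is local.
\end{theo}

If $\Delta v=-\Lambda\chi_{\{v>0\}}$ with $\Lambda$ smooth, the product rule gives
\begin{equation}\label{id}
\tfrac12\Delta v^2=|\nabla v|^2-\Lambda v^+,\qquad
\operatorname{div}\big(2\partial_iv\,\nabla v-|\nabla v|^2e_i\big)=-2\Lambda\,\partial_iv^+ .
\end{equation}
In the plane the second identity reads
\begin{equation}\label{hopf}
\partial_{\bar z}(v_z^2)=-\tfrac12\Lambda\,\partial_zv^+ .
\end{equation}

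\section{Main Results}
Throughout this section $u\not\equiv0$ is a solution of \eqref{eq}.

\subsection{The size of the singular set}
For $x^0\in\Sigma_d(u)$ put
$$P(r)=r^{2-n}\int_{B_r(x^0)}u^+,\qquad V=\frac P{S^2},\qquad
N(r)=N_{x^0}(r)=\frac{r^{2-n}}{S(r)^2}\int_{B_r(x^0)}(|\nabla u|^2-2u^+),$$
$$v_r(x)=\frac{u(x^0+rx)}{S(r)},\qquad \ep(r)=\frac{S(r)}{r^2}.$$
Then $\Delta v_r=-\ep(r)^{-1}\chi_{\{v_r>0\}}$ and $\ep(r)\to0$. The quotient $N$ belongs to the family considered in \cite{ST}. Our use of it follows \cite{VW}.

\begin{pro}[Frequency formula]\label{freq}
For $0<r<\operatorname{dist}(x^0,\partial\Omega)$ we have $S>0$, $N\ge2$ and
\begin{equation}\label{fr}
\frac{rS'}S=N+V,\qquad rN'=2\int_{\partial B_1}(x\cdot\nabla v_r-Nv_r)^2+2(N-2)V .
\end{equation}
Let $N_0=N(0+)$. As $r\to0$, we have $S(\rho r)/S(r)\to\rho^{N_0}$ for each $\rho>0$, the family $v_r$ is bounded in $W^{1,2}_{loc}(\R^n)$, and $\ep(r)^{-1}v_r^+\to0$ in $L^1_{loc}(\R^n)$. Each weak limit of $v_r$ is non-positive, homogeneous of degree $N_0$, and of norm $1$ in $L^2(\partial B_1)$.
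\end{pro}

\begin{proof}
Let $D=r^{2-n}\int_{B_r}(|\nabla u|^2-2u^+)$. As $\Phi\ge0$, we have $D\ge2S^2$. The identities \eqref{id}, the second tested with $x-x^0$, give
$$r(S^2)'=2r^{2-n}\int_{\partial B_r}uu_\nu=2(D+P),\qquad rD'=2r^{3-n}\int_{\partial B_r}u_\nu^2-4P .$$
So $S$ is non-decreasing, and expanding the square gives \eqref{fr} wherever $S>0$. Since $\int_{\partial B_1}(x\cdot\nabla v_r-Nv_r)v_r=V$, we get $rN'\ge2V^2$. Thus, as $r$ decreases within $\{S>0\}$, both $N$ and $\int V^2\,dr/r$ stay bounded, and $\log S$ cannot tend to $-\infty$ at a positive radius. Hence either $S>0$ for all $r$, or $u$ vanishes in the largest ball about $x^0$ in $\Omega$. Applied to interior points of $\{u=0\}$, this shows that the interior is closed in $\Omega$, hence empty. So $S>0$.

From $\int_0V^2\,dr/r<\infty$ and \eqref{fr} we get $S(\rho r)/S(r)\to\rho^{N_0}$. Then $V(r)\le CV(s)$ for $r\le s\le2r$, so $V(0+)=0$. Now
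$$\int_{B_R}\frac{v_r^+}{\ep(r)}=R^{n-2}\frac{S(Rr)^2}{S(r)^2}V(Rr),\qquad
\int_{B_R}|\nabla v_r|^2=R^{n-2}\frac{S(Rr)^2}{S(r)^2}(N+2V)(Rr).$$
This gives the bounds and the sign of the limits. Homogeneity follows by integrating \eqref{fr}, and the normalisation by compactness of the trace.
\end{proof}

By \eqref{fr}, both $\ep(r)$ and $r^{-N_0}S(r)$ are non-decreasing.

\begin{lem}[One-dimensional limits]\label{oned}
Let $\Delta v_j=-\Lambda_j\chi_{\{v_j>0\}}$ in a ball, where $\Lambda_j>0$ is smooth and $|\nabla\Lambda_j|\le C\Lambda_j$. Suppose that, locally, $v_j\to v$ weakly in $W^{1,2}$, $\Lambda_jv_j^+\to0$ in $L^1$, and $\partial_iv_j\to0$ in $L^2$ for $i<n$. Then $v^2$ is a polynomial in $x_n$ of degree at most $2$.
\end{lem}

\begin{proof}
The first identity in \eqref{id} gives $|\nabla v_j|^2\to\frac12\partial_n^2v^2$ in distributions. The second, with $i=n$, gives $\partial_n|\nabla v_j|^2\to0$.
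\end{proof}

\begin{theo}[Partial Regularity]\label{dim}
For every solution $u\not\equiv0$ of \eqref{eq}, the Hausdorff dimension of $\Sigma(u)$ is at most $n-2$.
\end{theo}

\begin{proof}
Let $s>n-2$. We use two facts from Federer's dimension reduction (see \cite[Chapter 11]{G}). At $\cH^s$-a.e.\ point $x$ of a set $E$ we have $\limsup_{r\to0}r^{-s}\cH^s_\infty(E\cap B_r(x))>0$; call such $x$ a density point. Also, $\cH^s_\infty$ is upper semicontinuous under Hausdorff convergence of compact sets.

The set $\Sigma_d(u)$ is closed in $\Omega$, because $\Phi_x(0+)$ is upper semicontinuous. Suppose $\cH^s(\Sigma_d(u))>0$. Pass to a subset of finite positive measure and apply Egorov's theorem. We obtain a compact $E\subset\Sigma_d(u)$ with $\cH^s(E)>0$ on which $N_x(r)\to N_x(0+)$ uniformly. In particular $N_x(0+)$ is continuous on $E$. At a density point $x^0\in E$ choose $r_j\to0$ such that $v_j=v_{r_j}\to v$ weakly and $\overline{B_1}\cap(E-x^0)/r_j$ converges to a set $E_\infty$ with $\cH^s(E_\infty)>0$.

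Let $y\in E_\infty$, and take $y_j\to y$ with $x_j=x^0+r_jy_j\in E$. For fixed $R$, the functions $N_j(\rho)=N_{x_j}(\rho r_j)$ tend to $N_0$ uniformly on $(0,R]$. By \eqref{fr} at $x_j$,
$$\int_{\partial B_\rho(y_j)}\big((x-y_j)\cdot\nabla v_j-N_j(\rho)v_j\big)^2\le\frac\rho2N_j'(\rho)\int_{\partial B_\rho(y_j)}v_j^2\le C_RN_j'(\rho).$$
The last step uses the monotonicity of $S(x_j,\cdot)$ and the trace inequality on $B_R(y_j)$. Hence $(x-y)\cdot\nabla v_j-N_0v_j\to0$ in $L^2_{loc}$. Subtracting the case $y=0$ gives $y\cdot\nabla v_j\to0$ in $L^2_{loc}$. Since $E_\infty$ spans at least a hyperplane, Lemma \ref{oned} shows that $v^2$ is a polynomial of degree at most $2$. But $v^2$ is non-zero and homogeneous of degree $2N_0\ge4$. So $\cH^s(\Sigma_d(u))=0$ for every non-trivial solution.

Now suppose $\cH^s(\Sigma(u))>0$. Then $\Sigma(u)$ has a non-degenerate density point. The $C^1$-convergence in Proposition \ref{mw} yields a blow-up limit $u_1\not\equiv0$ with $\cH^s(\Sigma(u_1))>0$. A non-zero harmonic quadratic form has rank at least $2$, so $u_1$ is a homogeneous solution of \eqref{eq}. By Remark \ref{three} the translations preserving $u_1$ form a subspace of dimension at most $n-2$. We may therefore repeat the argument for $u_1$ at a point outside this subspace. The new limit is invariant in one more direction. After finitely many steps this contradicts Remark \ref{three}.
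\end{proof}

\subsection{Blow-up limits in the plane}
From now on $n=2$. We call a sequence $v_j$ \emph{admissible} in a domain if it is bounded in $L^1_{loc}$ and
$$\Delta v_j=-\Lambda_j\chi_{\{v_j>0\}},\qquad\Lambda_j=\lambda_j|F_j'|^2 ,$$
where $\lambda_j>0$ and the $F_j$ are conformal maps converging locally uniformly to a conformal map. In the next two proofs we pass to $v_j\circ F_j^{-1}$, and so assume $\Lambda_j=\lambda_j$.

\begin{lem}[Compactness]\label{comp}
An admissible sequence is bounded in $W^{1,2}_{loc}$, and $\Lambda_jv_j^++|\nabla v_j^+|^2$ is bounded in $L^1_{loc}$. If $\lambda_j\to\infty$, the latter tends to $0$ in $L^1_{loc}$.
\end{lem}

\begin{proof}
The measures $\mu_j=-\Delta v_j\ge0$ are locally bounded, so $v_j$ is bounded in $L^p_{loc}$ for all $p<\infty$. Let $0\le\eta\le1$ be a cut-off function with support $E$, and let $f=\eta v_j^+$. Sobolev's inequality $\|f\|_{L^1}\le C|\{f\ne0\}|\,\|\nabla f\|_{L^2}$ gives $\lambda_j\int f\le C\mu_j(E)\|\nabla f\|_{L^2}$. The equation gives $\int|\nabla f|^2=\lambda_j\int\eta f+\int(v_j^+)^2|\nabla\eta|^2$. Therefore
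$$\int\big(\lambda_jf+|\nabla f|^2\big)\le C\mu_j(E)^2+C\int(v_j^+)^2|\nabla\eta|^2 .$$
Together with \eqref{id} this proves the bounds. If $\lambda_j\to\infty$, then $|\{v_j>0\}\cap E|\to0$, so the last integral tends to $0$. Any limit of $\mu_j$ lies in $W^{-1,2}_{loc}$ and hence has no atoms. Summing over finer and finer coverings of bounded overlap finishes the proof.
\end{proof}

The next lemma uses the classical fact that the total force on a steady vortex vanishes.

\begin{lem}[No pulses in a current]\label{nopulse}
Let an admissible sequence converge to $v$ in $L^1_{loc}$. Suppose that $v$ is harmonic near $z_0$, $v(z_0)<0$ and $\nabla v(z_0)\ne0$. Then $v_j<0$ in a fixed neighbourhood of $z_0$ for all large $j$.
\end{lem}

\begin{proof}
After a similarity, $z_0=0$, and $v$ is harmonic in $B_2$ with $v\le-2\sigma$ and $v_x\ge2\sigma>0$. Fix a large $j$ and put $\mu=-\Delta v_j$, $r_i=\frac12+2^{-i-1}$, $r_i'=(r_i+r_{i+1})/2$ and $M_i=\mu(B_{r_i})$. Write
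$$v_j=h_i+U_i,\qquad U_i(z)=\frac1{2\pi}\int_{B_{r_i}}\log\frac2{|z-z'|}\,d\mu(z').$$
As $j\to\infty$, $M_0\to0$ and $h_0\to v$ in $C^1(B_{r_0'})$. Also $\|h_i-h_{i-1}\|_{C^1(B_{r_i'})}\le C2^iM_{i-1}$.

We show by induction that $M_i\le4^{-i}M_0$. If this holds up to $i$, then $h_i\le-\sigma$ and $\partial_xh_i\ge\sigma$ in $B_{r_i'}$. From $|z-z'|\ge||z|-|z'||$ we get $\int_0^1\max_{\partial B_r}U_i\,dr\le CM_i$. So $v_j<0$ on $\partial B_r$ for all $r$ in a subset of $(r_{i+1},r_i')$ of measure at least $2^{-i-4}$. For these $r$,
$$0=\lambda_j\int_{B_r}\partial_xv_j^+=\int_{B_r}\partial_xv_j\,d\mu\ge\sigma M_{i+1}-\int_{B_r}\int_{B_{r_i}\setminus B_r}\frac{d\mu(z')\,d\mu(z)}{|z-z'|},$$
because the contribution of $B_r\times B_r$ cancels by antisymmetry. Integrate in $r$. A pair $(z,z')$ contributes only when $|z|<r\le|z'|$, so $2^{-i-4}\sigma M_{i+1}\le M_i^2$. This closes the induction once $M_0\le\sigma/64$.

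Hence $\mu(B_{1/2})=0$. So in $B_{1/2}$ the function $v_j$ is harmonic, non-positive and not identically zero.
\end{proof}

\begin{pro}[Degenerate blow-up limits]\label{blow}
At a degenerate point $k=2N_0$ is an integer, $k\ge4$. Each limit of $v_r$ as $r\to0$ is, after rotation,
$$v=-\pi^{-1/2}|\im z^{k/2}| .$$
Along the corresponding sequence the convergence is strong in $W^{1,2}_{loc}$, and $v_r$ is eventually negative on each compact set disjoint from the $k$ rays $\{v=0\}$.
\end{pro}

\begin{proof}
By \eqref{hopf}, Proposition \ref{freq} and Theorem \ref{em}, $v_z^2$ is entire, non-zero and homogeneous of degree $2N_0-2$. So $k$ is an integer, and after rotation $4v_z^2=-b^2N_0^2z^{k-2}$ with $b>0$. Then $N_0v=2\re(zv_z)=\pm bN_0\im z^{k/2}$ almost everywhere. The sign and the normalisation determine $v$. This function satisfies $\frac12\Delta v^2=|\nabla v|^2$, so \eqref{id} gives convergence of the Dirichlet integrals. The last claim is Lemma \ref{nopulse}.
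\end{proof}

\subsection{Thin layers}
We now study what happens along one ray, in a coordinate that straightens the limit.

\begin{defi}[Flat sequence]
A \emph{flat sequence} in a rectangle $Q=I\times(-b,b)$ is an admissible sequence $v_j\to-|y|$ in $L^1_{loc}(Q)$, with $\lambda_j=1/\ep_j$, together with numbers $\delta_j$ such that
$$\ep_j\le\delta_j\to0,\qquad\|\partial_xv_j\|_{L^2(Q)}\le C\delta_j .$$
We put $a(x)=\lim_j|F_j'(x,0)|^2$.
\end{defi}

In this subsection we fix a flat sequence and an arbitrary $Q'=I'\times(-b',b')\Subset Q$. We take $j$ large, drop it from the notation, and set
$$w=v-yv_y .$$

\begin{lem}[Confinement]\label{conf}
After vertical translations tending to $0$, the following holds with a constant $K$. There are a continuous function $G\ge1$ on $\overline{I'}$ with $\|G\|_{L^4}\le C$ and $G\le C|\log\delta|$, and points $z_x=(x,y_x)$ for $x\in\overline{I'}$, such that:

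1) $|y_x|\le C\delta G(x)$, and $|y_x-y_{x'}|\le C\delta$ if $|x-x'|\le\delta$.

2) $\int_{B_\rho(z_x)}|v|\le C\rho^3$ for $\delta\le\rho\le1/C$.

3) At each $(x,y)\in Q'$ with $s=|y-y_x|\ge K\delta$,
$$v<0,\qquad|v_x|+|v_y+\sgn(y-y_x)|\le C\delta/s+o(1),\qquad|w|\le C\delta G(x).$$
\end{lem}

\begin{proof}
Fix $\rho_0$ small compared with $b'$ and $\operatorname{dist}(Q',\partial Q)$, and let $\rho_i=2^{-i}\rho_0$. Call a disc $B_\rho(x,t)$, with $x\in\overline{I'}$ and $\rho,|t|\le\rho_0$, \emph{good} if
$$\int_{B_\rho(x,t)}\big|v+|y-t|\big|\le\sigma\rho^3 .$$
If $\sigma$ is a small enough constant, then $v$ is not harmonic in any good disc, but $v<0$ in its subset $B_{3\rho/4}(x,t)\cap\{|y-t|\ge\rho/100\}$. The second claim follows from Lemma \ref{nopulse} by rescaling and contradiction.

A \emph{chain} at $x$ is a list of good discs $B_{\rho_i}(x,t_i)$, $0\le i\le m$, with $t_0=0$ and $|t_{i+1}-t_i|\le\rho_i/100$. Chains with $m=0$ exist for large $j$. Given a chain, let $|y|\le b'$ and $s=|y-t_m|\ge\rho_m/4$. Then
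\begin{equation}\label{neg}
v<0\quad\text{in the disc of radius }\min(s,\rho_0)/4\text{ about }(x,y).
\end{equation}
Indeed, if $\rho_i/4\le s\le\rho_i/2$ we use the $i$-th disc and $|t_m-t_i|\le\rho_i/50$. If $s\ge\rho_0/2$ we use Lemma \ref{nopulse} directly. Let $E(x,s)\le C\delta$ be the $L^2$-norm of $v_x$ on $Q\cap\{|x'-x|<s\}$. Interior estimates for the harmonic function $v_x$, and $v_{yy}=-v_{xx}$, give at $(x,y)$
\begin{equation}\label{int}
|v_x|+s|D^2v|\le CE(x,s)/s,\qquad|v_y+\sgn(y-t_m)|\le C\delta/s+o(1).
\end{equation}
The second estimate follows from the first by integrating from $y=\pm b'$. Both are uniform over all chains.

We claim that, for some $K\ge1$ and all large $j$, every chain with $\rho_m\ge K\delta$ can be extended. If not, take non-extendable chains with $j\to\infty$ and $\rho_m/\delta\to\infty$. A subsequence of $v((x,t_m)+\rho_m\,\cdot)/\rho_m$ is admissible in $B_1$ with $\lambda=\rho_m/\ep\to\infty$, and its $x$-derivatives tend to $0$ in $L^2$. By Lemmas \ref{comp} and \ref{oned}, a limit $W$ is non-positive and $W^2$ is a polynomial in $y$. By \eqref{neg} and \eqref{int}, $W'=-1$ on $(\frac14,\frac12)$. Hence $W=-|y-\beta|$, and $|\beta|<1/100$ because $\sigma$ is small. Then $t_{m+1}=t_m+\beta\rho_m$ extends the chain for large $j$, a contradiction.

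For each $x$ choose a chain with $K\delta/2\le\rho_m<K\delta$ and put $y_x=t_m$. This gives 2) and the first two assertions of 3). Suppose $|x-x'|\le\delta$ and $|y_x-y_{x'}|>4(K+1)\delta$. Then \eqref{neg} at $(x,y_{x'})$ makes $v$ harmonic in the last disc of the chain at $x'$, which is impossible.

Finally set
$$G(x)=1+\delta^{-1}\int_\delta^{2b}E(x,s)\,\frac{ds}s\le C|\log\delta| .$$
Since $E\le C\delta$ and $\int E(x,s)^2dx\le Cs\delta^2$, we have $\|E(\cdot,s)\|_{L^4}\le C\delta s^{1/4}$. So $\|G\|_{L^4}\le C$. The function $\tilde w=v-(y-y_x)v_y$ is $O(\delta)$ at $s=K\delta$, by 2), \eqref{neg} and \eqref{int}. Also $|\tilde w_y|=s|v_{yy}|\le CE/s$. Thus $|\tilde w|\le C\delta G$ for $s\ge K\delta$. On the line $y=b'$ we have
$$y_x=(b'-v/v_y)+\tilde w/v_y .$$
The term in brackets tends to $0$ and has $x$-derivative $O(\delta)$. So $|y_x-y^*|\le C\delta G(x)$ for a constant $y^*\to0$. We translate by $y^*$, having started from a slightly larger $Q'$. Then 1) holds, and $w=\tilde w-y_xv_y$ satisfies 3).
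\end{proof}

Divide $I'$ into intervals of length between $\delta/2$ and $\delta$, and in each choose a point $x$ minimising $G$. Let $L$ be the union of the corresponding discs $B=B_{C\delta}(z_x)$, with $C$ so large that 3) applies in $Q'\setminus L$. By 2), for any choice of $x=x_j$, the functions $v(z_x+\delta\,\cdot)/\delta$ are admissible along a subsequence, with $\lambda=\delta/\ep$. Put $e=\Lambda v^++|\nabla v^+|^2$. Lemma \ref{comp} and the gradient estimate for Poisson's equation give, uniformly over the discs,
$$\int_B(v^2+\delta^2|\nabla v|^2)\le C\delta^4,\qquad\sup_B|\nabla v|\le C\delta/\ep,\qquad\int_Be\le\tau\delta^2 .$$
Here $\tau=\tau_j$ is bounded, and $\tau\to0$ if $\ep/\delta\to0$. On $B$ we have $|y|\le C\delta G(x)$. Summing over the discs and using $\|G\|_{L^4}\le C$, we obtain for every interval $J\subset I'$
\begin{gather}
\int_{Q'}e\le C\tau\delta,\qquad\int_{Q'\cap\{x\in J\}}|y|\,e\le C\tau\delta^2(|J|+\delta)^{3/4},\label{sum1}\\
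\int_L\big(v^2+w^2+\ep^2|\nabla v|^4\big)\le C\delta^3.\label{sum2}
\end{gather}
Locally off the axis $\{y=0\}$, $v$ is harmonic and $\nabla w=(v_x-yv_{xy},\,yv_{xx})=O(\delta)$. Moreover $w/\delta$ is bounded in $L^4(Q'\setminus L)$ and tends to $0$ in $L^2(L)$. So along a subsequence
$$\frac{v_x}\delta\to\xi\ \text{ weakly in }L^2(Q'),\qquad\frac w\delta\to\omega\ \text{ strongly in }L^2(Q'),\qquad\frac{(\partial_xv^\pm)^2}{\delta^2}\to\nu^\pm$$
as measures. Off the axis $\xi$ is harmonic and the convergence is smooth. Interior estimates give $y\nabla\xi\in L^2_{loc}(Q')$. Since $\nabla\omega=(\xi-y\xi_y,\,y\xi_x)$, the function $\omega$ is locally of class $W^{1,2}$ up to the axis from either side.

\begin{pro}[Balance law]\label{bal}
1) If $\ep/\delta\to0$ and $\xi=0$, then $\nu^\pm$ are concentrated on the axis, and $(\nu^-)'=(a'/a)\,\nu^+$ as distributions on $I'$.

2) If $\delta=\ep$, then $\nu^-$ has no atoms.
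\end{pro}

\begin{proof}
Let $T=v_xv_y^2-\frac13v_x^3$. For any smooth $v$, differentiation shows that
\begin{align}
\Delta(v_xw)&=\partial_x(2v_x^2+w\Delta v)-v_x\Delta v-\partial_y(yv_x\Delta v),\label{A}\\
\Delta T&=\partial_x\big((v_y^2-v_x^2)\Delta v\big)+\partial_y(2v_xv_y\Delta v).\label{B}
\end{align}
By approximation both hold in distributions for our $v$. Let $\varphi\in C_c^\infty(Q')$ be independent of $y$ near the axis, and hence near $\{v\ge0\}$ for large $j$. Put
$$\Lambda_0(x)=\Lambda(x,0),\qquad\psi=\varphi/\Lambda_0,\qquad\gamma=\Lambda_0\psi_x=\varphi_x-(\Lambda_0'/\Lambda_0)\varphi .$$
Write $\simeq$ for equality up to an error bounded by $C\|\varphi\|_{C^1}\int_{\supp\varphi}|y|\,e$. The derivatives of $\log\Lambda$ are bounded, $-w\Delta v=\Lambda(v^+-y\partial_yv^+)$, and $-v_x\Delta v=\Lambda\partial_xv^+$. Testing \eqref{A} with $\varphi$, \eqref{B} with $\psi$, and the equation with $\gamma v^+$, we get
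\begin{align*}
\int v_xw\,\Delta\varphi+2\int v_x^2\varphi_x&=\int v^+(\Lambda\varphi_x-\Lambda_x\varphi+y\Lambda_y\varphi_x)\simeq\int\Lambda v^+\gamma,\\
\int T\Delta\psi&=\int_{\{v>0\}}(v_y^2-v_x^2)\Lambda\psi_x\simeq\int_{\{v>0\}}(v_y^2-v_x^2)\gamma,\\
\int\Lambda v^+\gamma&=\int_{\{v>0\}}(v_y^2+v_x^2)\gamma+\int v^+v_x\gamma_x .
\end{align*}
Together these give
\begin{equation}\label{key}
2\int(\partial_xv^-)^2\varphi_x+2\int(\partial_xv^+)^2\frac{\Lambda_0'}{\Lambda_0}\varphi\simeq\int\big(T\Delta\psi-v_xw\,\Delta\varphi+v^+v_x\gamma_x\big).
\end{equation}
We divide by $\delta^2$ and let $j\to\infty$. Note that $\psi/\ep\to\varphi/a$ smoothly. By \eqref{sum2} and the Cauchy--Schwarz inequality, $\int v^+v_x\gamma_x$ and $\int_LT\Delta\psi$ are $O(\delta^{5/2})$. Outside $L$, the factor $v_y^2-\frac13v_x^2$ of $v_x$ in $T$ is bounded and tends to $1$ almost everywhere.

In case 1) the right-hand side of \eqref{key} is therefore $o(\delta^2)$. So is the error, by \eqref{sum1}. Since $v_x/\delta\to0$ locally uniformly off the axis, 1) follows.

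In case 2) we obtain
\begin{multline}\label{lim}
\Big|2\int\varphi_x\,d\nu^-+2\int\frac{a'}a\varphi\,d\nu^++\int\xi\omega\,\Delta\varphi-\int\xi\,\Delta\frac\varphi a\Big|\\ \le C\|\varphi\|_{C^1}(\operatorname{diam}\supp\varphi)^{3/4}.
\end{multline}
An atom can only lie on the axis, say at the origin. Take $\varphi=x\,\eta(x/\rho)\eta(y/\rho)$, where $\eta\in C_c^\infty(-2,2)$ equals $1$ on $[-1,1]$, and let $\rho\to0$. The first integral tends to $\nu^-(\{0\})$. The second integral and the right-hand side tend to $0$. So does the fourth integral, which is at most $C\|\xi\|_{L^2(B_{3\rho})}$. The third is at most
$$C\int_{B_{3\rho}\setminus B_\rho}\frac{|\xi\omega|}{|z|}.$$
By Hardy's inequality $\omega/(|z|\log|z|)$ is square integrable near $0$, so $\xi\omega/(|z|\log|z|)$ is integrable there. As $\sum1/i$ diverges, the last display tends to $0$ along a subsequence of $\rho=3^{-i}$. Hence $\nu^-(\{0\})=0$.
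\end{proof}

\begin{pro}[Regularity of thin layers]\label{layer}
Let $\delta=\ep$. For large $j$ we have $|\nabla v|\le C$ in $Q'$ and
$$Q'\cap\{v>0\}=\{g^-(x)<y<g^+(x)\}.$$
The zero set of $v$ in $Q'$ consists of the two graphs, and $\nabla v\ne0$ on them. Moreover $g^\pm\to0$ in $C^1$, and uniformly
$$\frac{g^+-g^-}\ep\to\frac2a,\qquad v=\frac a{2\ep}(g^+-y)(y-g^-)+o(\ep)\quad\text{in }Q'\cap\{v>0\}.$$
\end{pro}

\begin{proof}
Let $x_j\to x_0\in\overline{I'}$. By Lemma \ref{conf} 2), a subsequence of $W_j=v(z_{x_j}+\ep\,\cdot)/\ep$ converges in $C^1_{loc}(\R^2)$ to a superharmonic function $W$. It is harmonic in $\{W<0\}$ and satisfies $\Delta W=-a(x_0)$ in $\{W>0\}$. Proposition \ref{bal} 2), applied in a larger rectangle, gives for every $R$
$$\int_{B_R}(\partial_xW_j^-)^2=\ep^{-2}\int_{B_{R\ep}(z_{x_j})}(\partial_xv^-)^2\to0 .$$
So $W^-$ is a convex function of $y$ alone, affine where it is positive. By Lemma \ref{conf} 3) its slopes at $\pm\infty$ are $\pm1$. Thus $W^-=(y-\beta_+)^++(\beta_--y)^+$, and $\beta_-<\beta_+$ because $W\in C^1$. In the strip between, $W>0$ by the minimum principle. Uniqueness for the Cauchy problem on $y=\beta_+$ gives
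$$W=(\beta_+-y)-\tfrac12a(x_0)(\beta_+-y)^2$$
in the strip, whence $\beta_+-\beta_-=2/a(x_0)$. Since $x_j$ was arbitrary, the assertions follow from the $C^1$-convergence, Lemma \ref{conf} 3) and the implicit function theorem.
\end{proof}

\subsection{The shape of degenerate singularities}

\begin{theo}[Degenerate Points are Asterisks]\label{shape}
Let $u\not\equiv0$ solve \eqref{eq} in $\Omega\subset\R^2$, and let the origin be degenerate. Then $k=2N_0\ge4$ is an integer, and after a rotation the following holds as $r\to0$.

1) Uniformly in $\phi$,
$$u=-A(r)\,r^{k/2}\big(|\sin(k\phi/2)|+o(1)\big),$$
where $A$ is a positive constant if $k\ge5$, and $A(r)=\pi/(16|\log r|)$ if $k=4$.

2) In a punctured disc about $0$, the set $\{u>0\}$ is the union of $k$ cusps $\{\phi_l^-(r)<\phi<\phi_l^+(r)\}$, $l=1,\dots,k$. The set $\{u=0\}$ is the union of the $2k$ $C^1$-arcs $\phi=\phi_l^\pm(r)$, on which $\nabla u\ne0$, and
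$$\phi_l^\pm\to\frac{2\pi l}k,\qquad r(\phi_l^\pm)'\to0,\qquad\phi_l^+-\phi_l^-=(k+o(1))A(r)\,r^{k/2-2}.$$
\end{theo}

\begin{proof}
\emph{Step 1: natural coordinates.} Let
$$\mathcal Bg(z)=-\frac1\pi\,\mathrm{p.v.}\!\int\frac{g(z')}{(z-z')^2}$$
be the Beurling transform, so that $\partial_{\bar z}\mathcal Bg=\partial_zg$. By \eqref{hopf},
$$q_r=u_z^2+\tfrac12\mathcal B(u^+\chi_{B_r})$$
is holomorphic in $B_r$. We rescale it to
\begin{equation}\label{q}
q_{r,R}(z)=\frac{r^2q_{Rr}(rz)}{S(r)^2}=(\partial_zv_r)^2+\tfrac12\mathcal B\big(\ep(r)^{-1}v_r^+\chi_{B_R}\big).
\end{equation}
The argument of $\mathcal B$ has integral $p(r,R):=P(Rr)/S(r)^2$, which tends to $0$ for fixed $R$. So if $v_{r_j}\to v$, then $q_{r_j,R}\to v_z^2$ in distributions, hence locally uniformly in $B_R$. Where $q_{r,R}\ne0$, let $\bt_{r,R}$ be the unit complex number, determined up to sign, with $\bt_{r,R}^2\,q_{r,R}<0$. We regard it as a vector.

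Take a compact segment in $B_R\setminus\{0\}$ of a ray of $\{v=0\}$, and rotate it onto the positive real axis. Near it, suitable primitives $\zeta_j$ of $\sqrt{-4q_{r_j,R}}$ converge to $\pi^{-1/2}z^{k/2}$. With $F_j=\zeta_j^{-1}$, the functions $\tilde v_j=v_{r_j}\circ F_j$ are admissible in a rectangle and converge to $-|y|$. Here
$$\ep_j=\ep(r_j),\qquad a(x)=\mathrm{const}\cdot x^{4/k-2}.$$
By conformal invariance the measure $(\partial_x\tilde v_j)^2$ corresponds to $(\bt_{r_j,R}\cdot\nabla v_{r_j})^2$.

For small dyadic $r$ define
$$d(r)=\ep(r)+p(r,4)+\|\bt_{r,4}\cdot\nabla v_r\|_{L^2(B_2\setminus B_1)} .$$
The strong convergence in Proposition \ref{blow} gives $d(r)\to0$. Fix dyadic $\rho$ and $R\ge4\rho$. On $B_{2\rho}\setminus B_\rho$, the functions $q_{r,R}$ and $q_{r,4\rho}$ stay away from $0$ and differ by at most $C_\rho\,p(r,R)$. Hence for small $r$
\begin{equation}\label{cmp}
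\|\bt_{r,R}\cdot\nabla v_r\|_{L^2(B_{2\rho}\setminus B_\rho)}\le\frac{S(\rho r)}{S(r)}\,d(\rho r)+C_{\rho}\,p(r,R).
\end{equation}

\emph{Step 2: $d(r)\le C\ep(r)$.} Suppose not, and let $d^*(r)=\max_{s\le r}d(s)$, the maximum being over dyadic $s$. There are radii $r\to0$ at which $d^*/\ep$ tends to infinity and is at least as large as at all larger radii. As $\ep$ is non-decreasing, this remains true when $r$ is replaced by a radius at which $d^*(r)$ is attained. We obtain $r_j\to0$ and $\delta_j=d(r_j)$ such that $\ep_j/\delta_j\to0$ and, for dyadic $\rho$,
$$d(\rho r_j)\le\delta_j\quad\text{if }\rho\le1,\qquad d(\rho r_j)\le C_\rho\delta_j\quad\text{if }\rho>1 .$$
We may assume $v_{r_j}\to v$. For each $R$ we have $p(r_j,R)=O(\delta_j)$. So by \eqref{cmp}, all segments in $B_{R/2}\setminus\{0\}$ give flat sequences with these $\delta_j$. By \eqref{sum1} and Proposition \ref{blow}, the integral of $\ep_j^{-1}v_{r_j}^+$ over any fixed annulus is $o(\delta_j)$. Its integral over $B_\rho$, $\rho\le1$, is at most $\delta_jS(\rho r_j)^2/S(r_j)^2\le\rho^4\delta_j$. Therefore
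\begin{equation}\label{psmall}
p(r_j,R)=o(\delta_j)\quad\text{for every }R.
\end{equation}

Take $R=8$. Locally off the rays, \eqref{q} and \eqref{psmall} give $(\partial_zv_{r_j})^2=q_{r_j,8}+o(\delta_j)$. Hence $\bt_{r_j,8}\cdot\nabla v_{r_j}=2\re(\bt_{r_j,8}\,\partial_zv_{r_j})=o(\delta_j)$ there. This means that $\xi=0$. Let $\nu^\pm$ be subsequential limits of $\delta_j^{-2}(\bt_{r_j,8}\cdot\nabla v_{r_j}^\pm)^2$ in $B_4\setminus\{0\}$. They are concentrated on the rays. On each ray, in the coordinate $x=\pi^{-1/2}|z|^{k/2}$, Proposition \ref{bal} 1) gives
$$(\nu^-)'=-\Big(2-\frac4k\Big)\frac{\nu^+}x\le0 .$$
So $\nu^-$ has a non-negative, non-increasing density. By \eqref{cmp} and \eqref{psmall}, its mass on $\{\rho<|z|<2\rho\}$ is at most $\rho^k$ for dyadic $\rho\le1$. The corresponding $x$-interval has length $\mathrm{const}\cdot\rho^{k/2}$. Letting $\rho\to0$ we get $\nu^-=0$, and then $\nu^+=0$.

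Thus $\|\bt_{r_j,8}\cdot\nabla v_{r_j}\|_{L^2(B_2\setminus B_1)}=o(\delta_j)$. By \eqref{psmall} the same holds for $\bt_{r_j,4}$. All three terms of $d(r_j)=\delta_j$ are now $o(\delta_j)$, a contradiction.

\emph{Step 3: the cusps.} By Step 2 and \eqref{cmp}, every sequence of dyadic radii tending to $0$ has a subsequence for which the $\tilde v_j$ are flat with $\delta_j=\ep_j$. We apply Proposition \ref{layer} near the rays and Proposition \ref{blow} away from them.

Write $q_r(z)=\sum_mc_m(r)z^m$, $c=c_{k-2}$ and $\tilde A(r)=\pi^{-1/2}r^{-k/2}S(r)$. The convergence of $q_{r,1}$ shows that
\begin{equation}\label{c}
c(r)=-|c(r)|e^{-ik\vartheta(r)},\qquad|c(r)|=(1+o(1))\frac{k^2}{16}\tilde A(r)^2,
\end{equation}
with $\vartheta$ continuous, and that $v_r$ is close to the function $v$ of Proposition \ref{blow} rotated by $\vartheta(r)$. A layer of width $2\ep/a$ in the coordinate $\zeta$ has width $2\ep|\zeta'|$ in the coordinate $z$. For $u$, at distance $r$ from the origin, this is the width $k\tilde Ar^{k/2-1}$. So 1) and 2) hold with $\tilde A$ in place of $A$, provided that in 1) and in the limit of $\phi_l^\pm$ the angles are measured from $\vartheta(r)$. The parabolic profile in Proposition \ref{layer} also gives
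\begin{equation}\label{mass}
\int_{\partial B_r}u^+=(1+o(1))\,\frac k{12}\big(k\tilde Ar^{k/2-1}\big)^3 .
\end{equation}
It remains to find $\tilde A$ and to show that $\vartheta$ converges.

\emph{Step 4: the amplitude.} We follow one coefficient through the scales, in the spirit of \cite{ASW1}. By the definition of $q_r$,
\begin{equation}\label{cm}
c_m'(r)=-\frac{m+1}{2\pi}\int_{\partial B_r}u^+z^{-m-2}\,d\cH^1 .
\end{equation}
On $\{u>0\}\cap\partial B_r$ we have $-c(r)z^k=(1+o(1))|c(r)|r^k$. With \eqref{c} and \eqref{mass} this yields
\begin{equation}\label{ode}
\frac{c'}c=\frac{k-1}{2\pi}\int_{\partial B_r}\frac{u^+}{-c\,z^k}\,d\cH^1=(1+o(1))\frac{2k^2(k-1)}{3\pi}\,\tilde A\,r^{k/2-3}.
\end{equation}
The function $\tilde A$ is non-decreasing. If $k\ge5$, the right-hand side is therefore integrable at $0$, and $c$ has a non-zero limit. The theorem follows in this case.

If $k=4$, then $|c|^{1/2}=(1+o(1))\tilde A$, and the real part of \eqref{ode} reads
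$$\big(|c|^{-1/2}\big)'=-(1+o(1))\frac{16}{\pi r}.$$
Hence $\tilde A=(1+o(1))\pi/(16|\log r|)$.

\emph{Step 5: no spiralling when $k=4$.} Now $\ep(r)$ is comparable to $1/|\log r|$, and $|c'/c|\le C\ep/r$. By \eqref{mass} and \eqref{cm},
$$|c_m'(r)|\le C(m+1)r^{1-m}|\log r|^{-3}.$$
For $m=0,1$ we have $c_m(0+)=0$, because $q_{r,1}$ is locally bounded, and we integrate from $0$. For $m\ge3$ we integrate from a fixed $r_0$, using $s^{1-m}\le r^{3-m}s^{-2}$ for $s\ge r$. Summing the series gives
$$q_r(z)=c(r)z^2+O(r^2|\log r|^{-3})\quad\text{in }B_{r/2}.$$
So on $B_4\setminus B_{1/4}$ the direction $\bt_{r,8}$ differs by $O(\ep)$ from the direction defined by $c(r)z^2$. Consequently we still obtain flat sequences with $\delta=\ep$ if we use the coordinates $\zeta=\pm\pi^{-1/2}e^{-2i\vartheta(r)}z^2$.

Let $Y_r=\im(e^{-2i\vartheta(r)}z^2)$. By Lemma \ref{conf}, for small dyadic $r$ the oscillation of $Y_r$ on each component of $\{v_r>0\}\cap\{\frac12\le|z|\le2\}$ is at most $\ep(r)^{1/2}$. Let $\alpha(r)\le4$ be the supremum of $|Y_r|$ on $\{v_r>0\}\cap\{1\le|z|\le2\}$. Since $|\vartheta(r)-\vartheta(r/2)|\le C\ep(r)$, comparison with points on $|z|=\frac12$ gives
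$$\alpha(r)\le\tfrac14\alpha(r/2)+C\ep(r)^{1/2}.$$
Iterating, $\alpha\le C\ep^{1/2}$. Hence the argument of $-c\,z^4$ in the integral in \eqref{ode} is $O(\ep^{1/2})$. Taking imaginary parts, $|\vartheta'|\le Cr^{-1}|\log r|^{-3/2}$, which is integrable at $0$.
\end{proof}

\begin{cor}[Structure of Planar Free Boundaries]
For every solution $u\not\equiv0$ in $\Omega\subset\R^2$, the set $\Sigma(u)$ is discrete, and $\{u=0\}$ is locally a finite union of arcs of finite length.
\end{cor}

\begin{proof}
Near degenerate points this is Theorem \ref{shape}. At any other singular point, each blow-up limit vanishes on four or six rays, with non-zero gradient there (Proposition \ref{mw} and Remark \ref{three}). By $C^1$-convergence, in small annuli about the point $\{u=0\}$ consists of four or six almost radial arcs on which $\nabla u\ne0$.
\end{proof}

\begin{cor}[Construction of All Asterisks]\label{exist}
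Let $k\ge4$ and $M\ge k/4$. Every solution given by Proposition \ref{aw} has at the origin a degenerate point with exactly $k$ cusps.
\end{cor}

\begin{proof}
By symmetry $\nabla u(0)=0$. No non-zero harmonic quadratic form is invariant under rotation by $2\pi/k$, and neither is the solution in Remark \ref{three}. So the origin is degenerate, and the number $2N_0$ of cusps is a multiple of $k$. As $N$ is non-decreasing, it suffices to show that $N(1-)<k$.

Write $u=h+f-\kappa$ with $h=M\re z^k$. Then $f=0$ on $\partial B_1$ and $0\le-\Delta f\le1$. So $0\le f\le(1-r^2)/4$ and $\int|\nabla f|^2\le\int f\le\pi/8$. Also
$$\int_{B_1}u^+\ge\int_{\{h>0\}}(h-\kappa)=\frac{2M}{k+2}-\frac{\pi\kappa}2 .$$
Using $\int_{B_1}|\nabla h|^2=k\int_{\partial B_1}h^2$, we conclude that
\begin{align*}
\int_{B_1}(|\nabla u|^2-2u^+)-k\int_{\partial B_1}u^2&\le\frac\pi8-\frac{4M}{k+2}+\pi\kappa-2\pi k\kappa^2\\
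&\le\frac\pi8+\frac\pi{8k}-\frac k{k+2}<0 .\qedhere
\end{align*}
\end{proof}

\begin{rem}
The case $k=4$, $M=1$ is the degenerate solution of \cite[Corollary 4.4]{AW}. Adding dummy variables to these examples shows that the bound $n-2$ in Theorem \ref{dim} is attained by $\Sigma_d(u)$.
\end{rem}

\section{Open Questions}
For $n\ge3$ we have bounded only the dimension of the singular set. We do not know whether its $\cH^{n-2}$-measure is locally finite, or what $\{u>0\}$ looks like near a degenerate point. Theorem \ref{em}, Lemma \ref{comp} and the conformal coordinates used above are all specific to the plane.

\end{document}
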